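# A non-standard closed anti-de Sitter 5-manifold, and the space form problem in signature (q+2, q)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed Lorentzian 5-manifold of constant curvature −1 whose holonomy is Zariski dense. This disproves Zeghib's conjecture that closed anti-de Sitter manifolds of dimension at least five come from complex hyperbolic lattices. The manifold is a circle bundle over a branched cover of the Fermat cubic surface. We also prove that $\mathbf H^{q+2,q}$ has no compact quotient for $q\ge1$. This settles the smallest open case of Kobayashi's space form conjecture.

## 1. Introduction

Let $\mathbf H^{p,q}$ be the space of negative lines in $\mathbb R^{p,q+1}$. It has signature $(p,q)$ and curvature $-1$, and $\mathbf H^{p,1}$ is anti-de Sitter space.

Seppi, Smith and Toulisse [SST] classified the complete maximal spacelike $p$-submanifolds of $\mathbf H^{p,q}$. They used these to study Anosov groups with sphere boundary and the closed manifolds that such groups uniformize. We address the two basic questions about closed manifolds uniformized by $\mathbf H^{p,q}$ itself: for which $(p,q)$ do they exist, and do they all come from lattices?

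A *compact quotient* is a quotient by a discrete group of isometries acting properly discontinuously and cocompactly. It is *standard* if the group is virtually contained in a closed connected subgroup that acts properly.

### Previous results

**Closed anti-de Sitter manifolds.** These exist only in odd dimension, and they are complete by Klingler [Kl]. Kulkarni [Ku] observed that uniform lattices of $\mathrm U(n,1)$ give standard quotients of $\mathbf H^{2n,1}$. Goldman [Go] found non-standard ones for $n=1$.

For $n\ge2$, Zeghib [Ze] proved that a compact quotient either comes from $\mathrm U(n,1)$ or has Zariski dense holonomy. *Zeghib's conjecture* states that the second case never occurs; see [B+, Question 2.1]. It is known that standard quotients cannot be deformed into non-standard ones when $n\geq2$ [B+, §2.2]. Compact quotients by groups not isomorphic to lattices were known for the different space $\mathrm O(2n,2)/\mathrm U(n,1)$ [LM, MST].

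**Existence.** For $p,q\ge1$, Kobayashi's space form conjecture [Ko] states that $\mathbf H^{p,q}$ has a compact quotient only if $(p,q)$ is $(2n,1)$, $(4n,3)$ or $(8,7)$. Standard quotients exist in these cases.

The strongest known obstruction is due to Kassel, Morita and Tholozan [KMT, Theorem 1.7]: $p$ must be divisible by a Hurwitz–Radon power of 2. This power is 2 for $q=1$, is 4 for $q=2,3$, and is at least 8 for $q\geq 4$. They list the first open cases as
$$(4,2),\ (8,2),\ (8,4),\ (8,5),\ (8,6),$$
and they single out $(4,2)$ as their Question 1.15. A competing conjecture [KMT, Conjecture 1.14], which goes back to Kobayashi and Yoshino, predicts compact quotients in all these cases.

### New results

**Theorem A.** *There are a smooth complex projective surface $S$ and a faithful representation $\rho$ of $\Gamma=\pi_1(S)$ into $\mathrm{PO}_0(4,2)$ with the following properties.*

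1. *$\rho(\Gamma)$ acts freely, properly discontinuously and cocompactly on $\mathbf H^{4,1}$. The quotient is a circle bundle over $S$ whose fibres are timelike geodesics.*
2. *$\rho(\Gamma)$ is Zariski dense, and the quotient is not standard.*
3. *No finite-index subgroup of $\Gamma$ is isomorphic to a uniform lattice in $\mathrm U(2,1)$, or in any connected semisimple Lie group with finite centre.*
4. *$\Gamma$ is word hyperbolic with boundary $S^3$, and $\rho$ is Anosov with respect to the stabilizer of an isotropic 2-plane.*

*In particular, Zeghib's conjecture is false.*

**Theorem B.** *For $q\ge1$, the space $\mathbf H^{q+2,q}$ has no compact quotient.*

The new cases are $\mathbf H^{4,2}$ and $\mathbf H^{8,6}$. They answer [KMT, Question 1.15] and disprove [KMT, Conjecture 1.14]. Together with [KMT], Theorem B proves the space form conjecture for all $p\le7$.

We do not decide Zeghib's question in dimensions at least 7, or the remaining cases of Kobayashi's conjecture.

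Theorem A comes from the following uniformization theorem. We write line bundles additively in intersection numbers.

**Theorem C.** *Let $S$ be a compact connected complex surface with ample canonical bundle $K$. Let $N$ be a line bundle and let $\tau\in H^0(S,\mathrm{Sym}^2\Omega^1_S\otimes N)$. Suppose that $\det\tau\in H^0(S,K^2\otimes N^2)$ has a zero but is not identically zero, and that*
$$K\cdot(K+3N)<0,\qquad 3c_2(S)-K^2=\tfrac18\,(K+3N)^2. \tag{1}$$
*Then $S$ is aspherical, and $\pi_1(S)$ has a faithful representation into $\mathrm{PO}_0(4,2)$ satisfying items 1 and 2 of Theorem A.*

### Method and credit

In [SST], a closed manifold is described as a bundle over a cocompact maximal submanifold. We use a complex version of that picture. The universal cover $\widetilde S$ immerses as a holomorphic, hence maximal, spacelike surface in the space of negative lines of $\mathbb C^{2,2}$, with second fundamental form $\tau$. A bound in the spirit of Ishihara's [Is] gives $|\det\tau|<1$. Under the isogeny $\mathrm{SU}(2,2)\to\mathrm{SO}_0(4,2)$, this bound says that a family of timelike geodesics fibres $\mathbf H^{4,1}$.

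The immersion is obtained by adapting Simpson's uniformization of ball quotients [Si]. The circle bundle is analogous to the one used by Alessandrini and Li in dimension three [AL]. The surface $S$ is a Kummer cover in the style of Hirzebruch [Hi]. It was found by imposing integrality conditions of Deligne–Mostow type [DM] on Appell's rank four system $F_2$, whose geometry was studied by Sasaki and Yoshida [SY]. The proof uses no hypergeometric functions.

Theorem B rests on the Anosov property proved by Kassel and Tholozan [KT]. We compare the volumes of shadows in two different quadrics. For related volume estimates, see [PSW].

## 2. Quoted results

A *system of Hodge bundles* is a holomorphic bundle $W=\bigoplus W_i$ with holomorphic maps $\theta:W_i\to W_{i+1}\otimes\Omega^1$ such that $\theta\wedge\theta=0$. It is *stable* if every $\theta$-invariant coherent subsheaf of rank strictly between $0$ and $\operatorname{rk}W$ has smaller slope than $W$.

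**(F1)** [Si, Theorem 1, Proposition 3.4 and §8]. Let $(W,\theta)$ be a stable system of Hodge bundles of rank $r$ on a compact Kähler surface, with $2r\,c_2(W)=(r-1)c_1(W)^2$. Then $W$ has a Hermitian metric $h$ for which the $W_i$ are orthogonal and $D=\nabla+\theta+\theta^*$ is projectively flat. Here $\nabla$ is the Chern connection of $h$.

**(F2)** If $K_S$ is ample, then $T_S$ is semistable with respect to $K_S$. This follows from the Aubin–Yau and Kobayashi–Lübke theorems.

**(F3)** [Kl]. A closed Lorentzian manifold of constant curvature is geodesically complete.

**(F4)** [KT, Theorem 1.11 and Table 1(i)]. Let $p>k\ge2$, and let $\Gamma<\mathrm{SO}_0(p,k)$ be discrete and act properly discontinuously and cocompactly on $\mathbf H^{p,k-1}$. Then $\Gamma$ is word hyperbolic, $\partial\Gamma$ has covering dimension $p-1$, and $\Gamma$ is Anosov with respect to the stabilizer of an isotropic $k$-plane.

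In the situation of (F4), the Anosov property gives a continuous equivariant map $\xi$ from $\partial\Gamma$ to the space of isotropic $k$-planes. It is *transverse*: $\xi(x)\cap\xi(x')^\perp=0$ for $x\ne x'$.

## 3. Proof of Theorem C

Define rational classes
$$a=\tfrac14(K-N),\qquad b=-\tfrac14(K+3N).$$
Then $K=3a-b$ and $N=-a-b$. By (1), $b\cdot K>0$. Hence also $a\cdot K=\frac13(K^2+b\cdot K)>0$. The equality in (1) becomes
$$c_2(S)=3a^2-2a\cdot b+b^2. \tag{2}$$

### 3.1. A flat bundle

Set
$$W=W_0\oplus W_1\oplus W_2=\mathcal O_S\oplus T_S\oplus N,\qquad \theta_v(f,w,n)=(0,\ fv,\ \tau(v,w)).$$
Since $\tau$ is symmetric, $\theta\wedge\theta=0$.

**Lemma 3.1.** *$(W,\theta)$ is stable with respect to $K$, and $8c_2(W)=3c_1(W)^2$.*

*Proof.* We have $c_1(W)=N-K=-4a$. By (2),
$$c_2(W)=c_2(S)-K\cdot N=(3a^2-2a\cdot b+b^2)+(3a-b)\cdot(a+b)=6a^2.$$
This gives the Chern number identity. The slope of $W$ is $\mu=-a\cdot K$.

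Let $F$ be an invariant subsheaf of rank 1, 2 or 3. Pass to the graded sheaf for the filtration $W_2\subset W_1\oplus W_2\subset W$. This preserves rank, degree and invariance, so we may assume $F=F_0\oplus F_1\oplus F_2$ with $F_i\subset W_i$.

Since $\tau$ is generically nondegenerate, $F_1\ne0$ implies $F_2\ne0$. If $F_0\ne0$, then $F_1$ has rank 2 and $F$ has rank 4, which is excluded. So $F_0=0$, $F_2$ has rank 1, and $F_1$ has rank $r\in\{0,1,2\}$.

By (F2), $\deg F_1\le-rK^2/2$. Also $\deg F_2\le N\cdot K$. Therefore
$$\deg F-(r+1)\mu\le\Big(-\frac r2(3a-b)-(a+b)+(r+1)a\Big)\cdot K=-\frac r2\,a\cdot K-\Big(1-\frac r2\Big)b\cdot K<0.\qquad\square$$

Take $h$ and $D=\nabla+\Psi$ from (F1), where $\Psi=\theta+\theta^*$. The connection $D$ preserves the Hermitian form
$$h'=-h|_{W_0}+h|_{W_1}-h|_{W_2},$$
which has signature $(2,2)$. Its projective monodromy is thus a representation $\rho:\pi_1(S)\to\mathrm{PU}(2,2)$.

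For local computations, we tensor $W$ with a local fourth root of $(\det W)^{-1}$, equipped with the induced metric. Then $D$ is flat and preserves a unit volume element $\mathrm{vol}$. The identifications
$$T_S=\mathrm{Hom}(W_0,W_1),\qquad N=\mathrm{Hom}(W_0,W_2)$$
are unaffected by this twist. They give global Hermitian metrics on $T_S$ and $N$.

Choose a local unitary frame $e_0\in W_0$, $e_1,e_2\in W_1$, $e_3\in W_2$ with $e_0\wedge e_1\wedge e_2\wedge e_3=\mathrm{vol}$. Then
$$\Psi e_0=\phi_1e_1+\phi_2e_2,\qquad \Psi e_j=\bar\phi_je_0+\psi_je_3\ \ (j=1,2),\qquad \Psi e_3=\bar\psi_1e_1+\bar\psi_2e_2. \tag{3}$$
Here $(\phi_1,\phi_2)$ is a unitary coframe of type $(1,0)$, and $\psi_j=\sum_l\tau_{jl}\phi_l$, where $(\tau_{jl})$ is the symmetric matrix of $\tau$.

### 3.2. The pointwise bound

Let $u=|\det(\tau_{jl})|$. This is the norm of the holomorphic section $\det\tau$.

**Lemma 3.2.** *$u<1$ everywhere on $S$.*

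*Proof.* Put $\alpha=i\sum\phi_j\wedge\bar\phi_j$ and $\beta=i\sum\psi_j\wedge\bar\psi_j$. The part of the equation $D^2=0$ that preserves the grading is
$$F_\nabla+\theta\wedge\theta^*+\theta^*\wedge\theta=0.$$
So the curvature forms $iF$ of $W_0$, $W_2$ and $\det W_1$ are $\alpha$, $-\beta$ and $\beta-\alpha$ respectively. It follows that those of $K$ and $N$ are $3\alpha-\beta$ and $-\alpha-\beta$. On the connected dense open set $\{u>0\}$ we obtain
$$i\partial\bar\partial\log u^2=4(\beta-\alpha).$$

Let $Pf=\operatorname{tr}_\alpha(i\partial\bar\partial f)$. Since $\sum|\tau_{jl}|^2\ge2u$, we have
$$P\log u=2\Big(\sum|\tau_{jl}|^2-2\Big)\ge4(u-1)\ge4\log u.$$
If $\max u\ge1$, then $\log u$ is a subsolution of $P-4$ with a nonnegative interior maximum. By Hopf's strong maximum principle, $u$ is then a positive constant. This is impossible, because $\det\tau$ has a zero. $\square$

### 3.3. The developing map

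We recall the isomorphism $\mathrm{PU}(2,2)\cong\mathrm{PO}_0(4,2)$. Define an antilinear involution $*$ on $\Lambda^2\mathbb C^{2,2}$ by
$$\sigma\wedge*\sigma'=h'(\sigma,\sigma')\,\mathrm{vol},$$
and let $V$ be its fixed space. Write $e_{jl}=e_j\wedge e_l$. In any frame as above, $V$ consists of the vectors
$$(ze_{03}+\bar ze_{12})+(w_1e_{13}+\bar w_1e_{02})+(w_2e_{23}-\bar w_2e_{01}),\qquad z,w_1,w_2\in\mathbb C. \tag{4}$$
On $V$, the form $-\frac12h'$ equals $-|z|^2+|w_1|^2+|w_2|^2$. It has signature $(4,2)$ and is preserved by $\mathrm{SU}(2,2)$.

Trivialize the flat projective bundle over $\widetilde S$. Each $x\in\widetilde S$ then determines an orthogonal splitting $V=V_x^-\oplus V_x^+$, where $V_x^-=\{w_1=w_2=0\}$ and $V_x^+=\{z=0\}$. This splitting is independent of the frame and is $\rho$-equivariant. Define
$$\widehat M=\{(x,\ell):x\in\widetilde S,\ \ell\in\mathbb P(V_x^-)\},\qquad \mathrm{dev}:\widehat M\to\mathbf H^{4,1},\quad (x,\ell)\mapsto\ell.$$
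The quotient $M=\pi_1(S)\backslash\widehat M$ is a circle bundle over $S$, so it is a closed 5-manifold.

**Lemma 3.3.** *The map $\mathrm{dev}$ is a diffeomorphism.*

*Proof.* Let $\ell$ be spanned by $\sigma=ze_{03}+\bar ze_{12}$, with $|z|=1$. The tangent space of $\mathbf H^{4,1}$ at $\ell$ is
$$\sigma^\perp=(\sigma^\perp\cap V_x^-)\oplus V_x^+.$$
The fibre direction of $\widehat M$ maps onto the first summand.

The connection $\nabla$ preserves $V^\pm$. The $\nabla$-horizontal lift of $X\in T_x\widetilde S$ therefore maps to $\Psi_X\sigma$. By (3),
$$\Psi e_{03}=\phi_1e_{13}+\phi_2e_{23}+\bar\psi_1e_{01}+\bar\psi_2e_{02},$$
$$\Psi e_{12}=\psi_2e_{13}-\psi_1e_{23}-\bar\phi_2e_{01}+\bar\phi_1e_{02}.$$
Thus $\Psi_X\sigma$ lies in $V_x^+$, and its coordinates in (4) are
$$\begin{pmatrix}w_1\\w_2\end{pmatrix}=\begin{pmatrix}z+\bar z\tau_{12}&\bar z\tau_{22}\\-\bar z\tau_{11}&z-\bar z\tau_{12}\end{pmatrix}\begin{pmatrix}\phi_1(X)\\\phi_2(X)\end{pmatrix}.$$
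This matrix has determinant $z^2+\bar z^2\det(\tau_{jl})$, which is nonzero by Lemma 3.2. Hence $\mathrm{dev}$ is a local diffeomorphism.

The pulled-back metric descends to a Lorentzian metric of curvature $-1$ on $M$. It is complete by (F3). So $\mathrm{dev}$ is a local isometry from a complete connected manifold, and is therefore a covering map.

A fibre of $\widehat M$ maps bijectively onto the timelike geodesic $\mathbb P(V_x^-)$, which is a deformation retract of $\mathbf H^{4,1}$. The covering is thus surjective on fundamental groups, so it has one sheet. $\square$

Lemma 3.3 shows that $\rho$ is faithful and satisfies item 1 of Theorem A. It also shows that the inclusion of a fibre in $\widehat M$ is a homotopy equivalence. By the homotopy exact sequence, $\widetilde S$ is contractible.

### 3.4. Zariski density

Fix $x\in S$ with $u(x)>0$. Let $\mathbf G\subset\mathrm{PGL}(W_x)$ be the complex Zariski closure of the monodromy, and let $\mathfrak g\subset\mathfrak{sl}(W_x)$ be its Lie algebra. We must show that $\mathfrak g=\mathfrak{sl}(W_x)$.

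We first show that $\Psi_X\in\mathfrak g$ for all $X\in T_xS$, by an argument of Corlette [Co]. By Chevalley's theorem, $\mathbf G$ is the stabilizer of a line in some representation of $\mathrm{PGL}_4(\mathbb C)$. This line defines a flat line subbundle of the associated flat bundle.

The metric $h$ induces a metric on the associated bundle for which $\nabla$ is unitary and $\Psi$ is Hermitian. Since $\bar\partial\theta=0$, the Kähler identities give $\nabla^*\Psi=0$ for any Kähler metric on $S$.

Let $s$ be a nonzero local flat section of the line subbundle, so that $\nabla s=-\Psi s$. The 1-form $d\log|s|=-h(\Psi s,s)/|s|^2$ is globally defined. In an orthonormal tangent frame $(X_j)$, its divergence is
$$2\sum_j\left(\frac{|\Psi_{X_j}s|^2}{|s|^2}-\frac{h(\Psi_{X_j}s,s)^2}{|s|^4}\right)\ge0.$$
The divergence has integral zero, so equality holds in the Cauchy–Schwarz inequality. Thus every $\Psi_X$ preserves the line, and $\Psi_X\in\mathfrak g$. Since $\mathfrak g$ is complex, it contains all $\theta_v$ and $\theta_v^*$.

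By Takagi's factorization, we can choose the frame at $x$ so that $(\tau_{jl})=\operatorname{diag}(t_1,t_2)$ with $0<t_1\le t_2$. Lemma 3.2 gives $t_1<1$. Let $E_{jl}$ be the matrix unit sending $e_l$ to $e_j$. Then $\mathfrak g$ contains
$$A_1=E_{10}+t_1E_{31},\qquad A_2=E_{20}+t_2E_{32},$$
and their adjoints.

The operator $\operatorname{ad}[A_1,A_1^*]$ has eigenvalue $2-t_1^2$ on $E_{10}$ and eigenvalue $2t_1^2-1$ on $E_{31}$. These are distinct, so $E_{10},E_{31}\in\mathfrak g$. Likewise $E_{01},E_{13}\in\mathfrak g$. Finally $[A_2,E_{01}]=E_{21}$ and $[E_{10},A_2^*]=E_{12}$. These six matrix units generate $\mathfrak{sl}_4(\mathbb C)$, so $\rho$ has Zariski dense image.

Suppose a closed connected subgroup contains a finite-index subgroup of the image. Its Lie algebra is then a nonzero ideal of the simple algebra $\mathfrak{so}(4,2)$. So it is the whole group, which does not act properly. The quotient is therefore not standard, and Theorem C is proved. $\square$

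## 4. The surface, and the proof of Theorem A

### 4.1. Eighteen lines on the Fermat cubic

Let $Y=\{x_0^3+x_1^3+x_2^3+x_3^3=0\}\subset\mathbb{CP}^3$, with hyperplane class $H$. Then $H^2=3$, $K_Y=-H$ and $\chi(Y)=9$.

For cube roots of unity $\zeta$ and $\eta$, consider the eighteen lines
$$L_{\zeta\eta}=\{x_0+\zeta x_1=x_2+\eta x_3=0\},\qquad L'_{\zeta\eta}=\{x_0+\zeta x_2=x_1+\eta x_3=0\}.$$
They lie on $Y$, and twelve linear forms occur in their equations. The incidences are as follows.

- Each of the twelve forms cuts $Y$ in three of the lines, and each line lies in exactly two of these twelve planes.
- The three lines in such a plane meet at one point, which has two zero coordinates. Apart from these points, lines of the same family are disjoint.
- $L_{\zeta\eta}$ meets $L'_{\zeta'\eta'}$ if and only if $\zeta\eta'=\zeta'\eta$. The intersection point has no zero coordinate.

So the arrangement has 12 triple points and 27 double points. Each line contains 2 triple points and 3 double points.

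Let $\widehat Y$ be the blow-up of $Y$ at the 12 triple points. Let $E$ be the sum of the exceptional curves, and let $L$ be the sum of the strict transforms of the lines. Each family of nine lines is cut out on $Y$ by a cubic form, so
$$L\equiv6H-3E,\qquad E^2=-12,\qquad H\cdot E=0,\qquad K_{\widehat Y}=-H+E.$$
The divisor $\Delta=L+E$ has simple normal crossings, with $27+36=63$ nodes.

### 4.2. A cover with branching order five

The twelve linear forms define a map $\widehat Y\setminus\Delta\to(\mathbb C^*)^{12}/\mathbb C^*$. It induces a homomorphism
$$\varphi:\pi_1(\widehat Y\setminus\Delta)\to(\mathbb Z/5)^{12}/\langle(1,\dots,1)\rangle.$$
Let $\pi:S\to\widehat Y$ be the connected normal finite cover associated with $\ker\varphi$. Equivalently, we adjoin fifth roots of the ratios of the twelve forms. Let $d$ be the degree of $\pi$.

A meridian of a line maps to a vector with two entries equal to 1 and all others zero. A meridian of an exceptional curve maps to the sum of the three corresponding line vectors. Its nonzero entries are $3,1,1,1$.

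At any node of $\Delta$, the two meridian vectors have different supports, and the union of the supports has four elements. They are therefore linearly independent over $\mathbb Z/5$, even modulo $(1,\dots,1)$.

It follows that $\pi$ has the local form $(s,t)\mapsto(s^5,t^5)$ over the nodes, and $(s,t)\mapsto(s,t^5)$ over the other points of $\Delta$. Thus $S$ is a smooth projective surface.

Write $L_S$ and $E_S$ for the reduced preimages, so that $\pi^*L=5L_S$ and $\pi^*E=5E_S$. We keep the letters $H$ and $E$ for the pulled-back classes. The ramification formula gives
$$K\equiv-H+E+\tfrac45(6H-2E)=\tfrac15(19H-3E).$$
Hence
$$K^2=\frac{361\cdot3-9\cdot12}{25}\,d=\frac{975}{25}\,d. \tag{5}$$

We check that $K$ is ample. On $\widehat Y$, the effective divisor $L$ has intersection $6-3\cdot2=0$ with each of its components, so it is nef. The class $19H-3E\equiv13H+L$ is therefore positive on every non-exceptional curve. It has degree 3 on each exceptional curve, and its square is positive. By the Nakai–Moishezon criterion it is ample. Since $\pi$ is finite, $K$ is ample.

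To compute $c_2(S)=\chi(S)$, we stratify $\widehat Y$. Each component of $L$ contains 5 nodes, each component of $E$ contains 3 nodes, and $\chi(\widehat Y)=21$.

| Stratum | Euler characteristic | Number of sheets |
|---|---|---|
| nodes of $\Delta$ | $63$ | $d/25$ |
| smooth part of $\Delta$ | $18(2-5)+12(2-3)=-66$ | $d/5$ |
| $\widehat Y\setminus\Delta$ | $21+66-63=24$ | $d$ |

Therefore
$$c_2(S)=\Big(24-\frac{66}5+\frac{63}{25}\Big)d=\frac{333}{25}\,d,\qquad 3c_2(S)-K^2=\frac{24}{25}\,d. \tag{6}$$

### 4.3. The symmetric differential

Let $\mathrm{II}\in H^0(Y,\mathrm{Sym}^2\Omega^1_Y\otimes\mathcal O(3))$ be the projective second fundamental form of $Y$. At $[x]$, it is the quadratic form $\sum x_jv_j^2$ on the space $\{v:\sum x_j^2v_j=0\}/\mathbb Cx$. It has three properties.

- It is nondegenerate where $x_0x_1x_2x_3\ne0$. Indeed, $\sum x_jv_j^2$ is then nondegenerate on $\mathbb C^4$, the vector $x$ is isotropic, and the space above is $x^\perp/\mathbb Cx$.
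- It vanishes on the direction of any line contained in $Y$. To see this, expand $\sum(x_j+tv_j)^3=0$ in $t$.
- It is zero at each triple point, since it vanishes there on three distinct directions.

Let $\tau_0$ be the pull-back of $\mathrm{II}$ to $S$ as a twisted symmetric differential.

Near a general point of one of the lines, choose coordinates $(v,w)$ on $Y$ in which the line is $w=0$. Then
$$\mathrm{II}=wf_1\,dv^2+f_2\,dv\,dw+f_3\,dw^2$$
with the $f_j$ holomorphic. Substituting $w=t^5$ shows that $\tau_0$ vanishes to order at least 4 along $L_S$.

Near a general point of $E_S$, let $t$ be a local equation for $E_S$. Coordinates on $Y$ centred at the triple point pull back to multiples of $t^5$, so their differentials pull back to multiples of $t^4$. The coefficients of $\mathrm{II}$ vanish at the triple point, so they pull back to multiples of $t^5$. Thus $\tau_0$ vanishes to order at least $5+4+4=13$ along $E_S$.

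We divide out only 11 of these 13 orders. Put
$$N=\mathcal O_S(3H-4L_S-11E_S).$$
Then $\tau_0$ defines a holomorphic section $\tau$ of $\mathrm{Sym}^2\Omega^1_S\otimes N$. Its determinant is not identically zero, and it vanishes along $E_S$.

Numerically,
$$N\equiv3H-\tfrac45(6H-3E)-\tfrac{11}5E=\tfrac15(-9H+E),\qquad K+3N\equiv-\tfrac85H.$$
Hence $K\cdot(K+3N)<0$. By (6),
$$\tfrac18(K+3N)^2=\tfrac18\cdot\tfrac{64}{25}\cdot3d=\tfrac{24}{25}\,d=3c_2(S)-K^2.$$
All the hypotheses of Theorem C hold.

### 4.4. Proof of Theorem A

Theorem C gives items 1 and 2, and shows that $S$ is aspherical.

By (5) and (6), the signature of $S$ is $\frac13(K^2-2c_2)=\frac{103}{25}d$. So every finite cover of $S$ has
$$|\mathrm{signature}|/\chi=103/333.$$
Suppose the fundamental group of such a cover were a uniform lattice as in item 3. This group is torsion-free, so the cover would be homotopy equivalent to a closed locally symmetric 4-manifold of noncompact type. Such a manifold is modelled on $\mathbb H^4$, $\mathbb H^2\times\mathbb H^2$ or $\mathbb H^2_{\mathbb C}$. By Hirzebruch proportionality, the ratio above would be $0$, $0$ or $1/3$. This proves item 3.

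Item 4 follows from (F4) and Lemma 5.1 below, applied to the preimage of $\rho(\Gamma)$ in $\mathrm{SO}_0(4,2)$. $\square$

## 5. Proof of Theorem B

We begin with a topological lemma. Its parity conclusion is already known (see [KMT]).

**Lemma 5.1.** *In the situation of (F4), $\partial\Gamma$ is homeomorphic to $S^{p-1}$, every nonzero isotropic vector lies in exactly one $\xi(x)$, and $p$ is even.*

*Proof.* Split $\mathbb R^{p,k}$ orthogonally into a positive part $\mathbb R^p$ and a negative part $\mathbb R^k$. Then $\xi(x)$ is the graph of a Euclidean isometric embedding $T_x:\mathbb R^k\to\mathbb R^p$. For each unit vector $e\in\mathbb R^k$, the map
$$f_e:\partial\Gamma\to S^{p-1},\qquad x\mapsto T_xe$$
is continuous. It is injective by transversality.

The image of $f_e$ has dimension $p-1$, so it has nonempty interior by the Menger–Urysohn theorem. Since $\Gamma$ acts minimally on $\partial\Gamma$, it follows that $\partial\Gamma$ is a closed $(p-1)$-manifold. By invariance of domain, every $f_e$ is a homeomorphism. This proves the first two claims.

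Since $k\ge2$, the maps $f_e$ and $f_{-e}=-f_e$ are homotopic. So the antipodal map of $S^{p-1}$ has degree 1, and $p$ is even. $\square$

Now put $k=q+1\ge2$, and suppose that $\mathbf H^{k+1,k-1}$ has a compact quotient. After passing to finite index, its group $\Gamma$ lies in $G=\mathrm{SO}_0(k+1,k)$. By Lemma 5.1, $k$ is odd and $\partial\Gamma\cong S^k$.

Write vectors as $v=(y,s,z)\in\mathbb R^k\times\mathbb R\times\mathbb R^k$, with
$$\langle v,v\rangle=2\,y\cdot z+s^2.$$
For $t\in\{0,1\}$, let $Q_t=\{v\ne0:\langle v,v\rangle=t\}$. Both quadrics have dimension $2k$. Each will give a finite measure on $\partial\Gamma$, and we will show that the two measures are incompatible.

### 5.1. Two measures on the boundary

For an isotropic $k$-plane $\xi$, the set $\xi^\perp\cap Q_1$ consists of two affine $k$-planes $\pm n+\xi$. We select one of them as follows.

Choose a basis $v_1,\dots,v_k$ of $\xi$ and vectors $w_1,\dots,w_k$ with $\langle v_j,w_l\rangle=\delta_{jl}$. The top-degree element
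$$v_1\wedge w_1\wedge\dots\wedge v_k\wedge w_k\wedge n \tag{7}$$
is nonzero and depends only on $n+\xi$. Let $\xi^+$ be the affine plane for which (7) is positively oriented. The map $\xi\mapsto\xi^+$ is continuous and $G$-equivariant.

If $\xi$ and $\xi'$ are transverse, then $\xi^+\cap\xi'^+=\varnothing$. Indeed, suppose $n$ lies in both, and choose the $w_j$ in $\xi'$. Exchanging the roles of $\xi$ and $\xi'$ multiplies (7) by $(-1)^k=-1$, a contradiction.

For $U\subset\partial\Gamma$, put
$$Q_0(U)=\bigsqcup_{x\in U}\big(\xi(x)\setminus\{0\}\big),\qquad Q_1(U)=\bigsqcup_{x\in U}\xi(x)^+.$$
By Lemma 5.1, $Q_0(\partial\Gamma)=Q_0$. The bundle over $\partial\Gamma$ with fibres $\xi(x)^+$ is a topological $2k$-manifold, and it injects continuously into $Q_1$. By invariance of domain, *$Q_1(U)$ is open in $Q_1$ whenever $U$ is open.*

Let $\lambda_t$ be the $G$-invariant measure on $Q_t$ obtained by dividing Lebesgue measure by the differential of the quadratic form. It is finite on bounded sets. Explicitly,
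$$\lambda_1=\frac{dy\,dz}{2|s|}\ \text{ where }s\ne0,\qquad \lambda_0=\frac{dy\,ds\,d\mathcal H^{k-1}(z)}{2|y|}\ \text{ where }y\ne0. \tag{8}$$
In the second formula, $z$ ranges over the hyperplane $2y\cdot z=-s^2$. The omitted sets have measure zero.

Let $B$ be the closed Euclidean ball of radius 2 about the origin. Define finite Borel measures on $\partial\Gamma$ by
$$m_t(U)=\lambda_t\big(Q_t(U)\cap B\big).$$
Then $m_0(\partial\Gamma)=\lambda_0(Q_0\cap B)>0$.

### 5.2. Shadows

Fix a Cayley graph of $\Gamma$ and a large number $R$. The *shadow* $O(\gamma)\subset\partial\Gamma$ is the compact set of endpoints of geodesic rays from $1$ that pass within distance $R$ of $\gamma$. We use two standard facts.

**(S1)** For each $n$, the shadows with $|\gamma|=n$ cover $\partial\Gamma$, with multiplicity at most a constant $m$ independent of $n$.

**(S2)** Suppose $\gamma_j^{-1}\to x_-\in\partial\Gamma$. Then there are a nonempty open set $U$ and a compact set $C\not\ni x_-$ such that $U\subset\gamma_j^{-1}O(\gamma_j)\subset C$ for all large $j$.

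Fact (S1) holds because rays with the same origin and endpoint stay uniformly close. For (S2), hyperbolicity gives a constant $c$, independent of $R$, such that for large $j$
$$\{x:(x|x_-)_1\le R-c\}\subset\gamma_j^{-1}O(\gamma_j)\subset\{x:(x|x_-)_1\le R+c\}.$$
Here $(\cdot|\cdot)_1$ is the Gromov product. We fix $R$ so large that the left-hand set has nonempty interior for every $x_-$.

**Lemma 5.2.** *$m_0(O(\gamma))/m_1(O(\gamma))\to0$ as $|\gamma|\to\infty$.*

*Proof.* It suffices to show that every sequence $\gamma_j\to\infty$ has a subsequence along which the ratio tends to 0. Take Cartan decompositions
$$\gamma_j=\kappa_j'\,a_j\,\kappa_j,\qquad a_j(y,s,z)=(A_jy,\ s,\ A_j^{-1}z).$$
Here $\kappa_j,\kappa_j'\in G$ are Euclidean isometries, and $A_j$ is diagonal with entries at least 1. Pass to a subsequence so that $\kappa_j\to\kappa$ and $\gamma_j^{-1}\to x_-$.

The singular value gap and the Cartan description of the boundary map of an Anosov group [GGKW, Theorems 1.3 and 5.3] give
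$$\|A_j^{-1}\|\to0,\qquad \kappa\,\xi(x_-)=\{y=0,\ s=0\}.$$
Take $U$ and $C$ from (S2). By transversality, $\kappa\xi(x)$ meets $\{y=0\}$ only at the origin for every $x\in C$. By invariance of $\lambda_t$,
$$m_t(O(\gamma_j))=\lambda_t\Big(\kappa_jQ_t\big(\gamma_j^{-1}O(\gamma_j)\big)\cap a_j^{-1}B\Big),$$
where
$$a_j^{-1}B=\{|A_jy|^2+s^2+|A_j^{-1}z|^2\le4\}.$$
Below, $j$ is large and the constants $c_1,\dots,c_4>0$ do not depend on $j$.

*Upper bound for $m_0$.* By compactness of $C$, we have $|s|+|z|\le c_1|y|$ on $\kappa_jQ_0(C)$. Integrating (8) first in $z$ and $s$ gives
$$m_0(O(\gamma_j))\le c_2\int_{|A_jy|\le2}|y|^{k-1}\,dy\le c_3\,\frac{\|A_j^{-1}\|^{k-1}}{\det A_j}.$$

*Lower bound for $m_1$.* Pick $x\in U$. The plane $\kappa\xi(x)$ projects isomorphically onto the $y$-space. So $\kappa\xi(x)^+$ contains a point $(0,\epsilon,z_0)$ with $\epsilon=\pm1$. Since $\kappa Q_1(U)$ is open, for small $r>0$ it contains the compact set
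$$\mathcal N=\Big\{\big(y,\ \epsilon\sqrt{1-2y\cdot z},\ z\big):|y|\le r,\ |z-z_0|\le r\Big\}.$$
We may assume $\frac12\le s^2\le2$ on $\mathcal N$. By compactness, $\mathcal N\subset\kappa_jQ_1(U)$ for large $j$.

For large $j$, the condition $|A_jy|\le1$ implies $|y|\le r$, and $|A_j^{-1}z|\le1$ holds on $\mathcal N$. So all points of $\mathcal N$ with $|A_jy|\le1$ lie in $a_j^{-1}B$. By (8),
$$m_1(O(\gamma_j))\ge\frac{c_4}{\det A_j}.$$

The ratio is thus at most $(c_3/c_4)\|A_j^{-1}\|^{k-1}$. This tends to 0 because $k\ge2$. $\square$

To conclude, let $\varepsilon_n$ be the largest of these ratios over $|\gamma|=n$. By (S1) and Lemma 5.2,
$$0<m_0(\partial\Gamma)\le\sum_{|\gamma|=n}m_0(O(\gamma))\le\varepsilon_n\sum_{|\gamma|=n}m_1(O(\gamma))\le\varepsilon_n\,m\,m_1(\partial\Gamma)\longrightarrow0.$$
This contradiction proves Theorem B. $\square$
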